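\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cD{{\mathcal D}}
\def\cC{{\mathcal C}}
\def\cN{{\mathcal N}}
\def\cX{{\mathcal X}}
\def\cL{{\mathcal L}}
\def\eps{\varepsilon}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\parindent 0pt
\parskip 4pt

\title{\textbf{Absorbing potentials and smoothness of the density of states
for finitely valued disorder}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.}
We prove that the density of states of the Anderson model on $\Z^d$, $d\geq3$,
is infinitely differentiable on the whole real line for an open and dense set
of single site laws on any given interval. In particular this holds when the
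potential is uniformly distributed on $N$ equally spaced values, with $N$
large. No localization is assumed and the disorder may be weak. We also show
that the averaged Green function is smooth up to the real axis and decays
exponentially.

\section{Introduction}

This paper deals with the regularity of the density of states of a random
Schr\"odinger operator whose potential takes finitely many values. We first fix
the setting. On $\ell^2(\Z^d)$ let
\[
H=\Delta+V,\qquad \Delta\psi(x)=\sum_{y\sim x}\psi(y),
\]
where the $V(x)$ are independent, with a common law $\mu$ carried by an
interval $[a,b]$. The length $b-a>0$ is arbitrary and plays the role of the
coupling constant. The integrated density of states and the averaged Green
function are
\[
\cN_\mu(E)=\E\langle\delta_0,1_{(-\infty,E]}(H)\delta_0\rangle,\qquad
\overline G_\mu(x;z)=\E\,(H-z)^{-1}(0,x),\quad \Im z>0 .
\]
In Problem 12C of \cite{Si}, Simon asked whether $\cN_\mu$ is $C^\infty$ at all
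couplings, and in particular across the mobility edge. If $\mu$ has a bounded
density then $\cN_\mu$ is Lipschitz continuous, by Wegner's estimate \cite{We}.
For regular laws, higher smoothness is known in dimension one \cite{ST}, at
large disorder \cite{CFS,BCKP}, in the region of localization \cite{DKM}, and
for the exactly solvable Cauchy law \cite{Ll}. Localization cannot be expected
in general: absolutely continuous spectrum at weak disorder, for $d\geq3$, has
been announced in \cite{OA}.

When $\mu$ has finite support, which is the natural model for an alloy, Wegner's
argument is not available and even the existence of a density is a problem. In
dimension one the density of states may be singular \cite{CKM}, while Bourgain
\cite{Bo} obtained finite smoothness for special small couplings. For $d\geq2$
the general estimate is the log-H\"older continuity of Craig and Simon
\cite{CS}. Imbrie \cite{Im} considered the uniform law on $N$ equally spaced
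points. He proved a modulus of continuity $|\log\delta|^{-p}$, with $p$
arbitrary, for $N$ large and a coupling which is large depending on $N$. The
proofs of localization near the edge for Bernoulli potentials \cite{DS,LZ,LLZ}
use weak Wegner estimates, which do not give a density. To our knowledge, no
non-degenerate finitely supported law is shown in the literature to have an
absolutely continuous density of states on $\Z^3$.

We prove that many such laws have a smooth one. Consider a reference law $\nu$
with the following property.

\textbf{(H)} \emph{$\nu$ has a density $\rho$ which vanishes outside $[a,b]$,
is continuous and positive on $(a,b)$, and satisfies
$\|\rho(\cdot+t)-\rho\|_{L^1}\leq C|t|^\alpha$ for some $\alpha\in(0,1)$.}

The uniform law is an example. We say that a law $\mu$ on $[a,b]$ is
\emph{$h$-close} to $\nu$ if the two laws admit a coupling with $|V-V'|\leq h$
almost surely. Our main result (Theorem \ref{main}) is that for $d\geq3$ there
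exists $h>0$ such that every $\mu$ which is $h$-close to $\nu$ satisfies
\[
\cN_\mu\in C^\infty(\R),\qquad
\sup_{\Im z>0}|\partial_z^k\overline G_\mu(x;z)|\leq C_ke^{-c|x|},\quad k\geq0 .
\]
The same $h$ works for all $k$. So the answer to Simon's question is positive,
in dimension $d\geq3$, for an open dense set of laws. This set contains $\nu$
and, which is the main point, all sufficiently fine discretizations of $\nu$.
For Imbrie's law the conclusion holds at any given coupling as soon as $N$ is
large, the threshold depending on $d$ and on the coupling. The case $N=2$ and
the dimension $d=2$ are not settled here.

The proof expands $\overline G_\mu$ in contours. The term with a contour of size
$n$ is analytic in a strip of width $e^{-o(n)}$, and we have to show that it is
exponentially small in $n$. We write $\mu=\nu+(\mu-\nu)$ near the contour only.
For $\nu$, an integration by parts against the Cauchy kernel shows that
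averaging acts as an absorbing (imaginary) potential at a positive density of
sites. For $\mu-\nu$, we show that many sites next to absorbing ones are far
from resonance, so that each of them contributes a factor of order $h$. Several
ingredients are borrowed. Turning an average into absorption is the mechanism of
Lloyd's model \cite{Ll}. The contours are those of Peierls. Lemma \ref{res}
starts from the cone property of the lattice equation (see \cite{CS,LZ}), and
the spectral edges are treated by the usual Lifshitz tail argument. Estimates
which are uniform over all solutions, obtained by revealing the potential
adaptively, also appear in \cite{LLZ}, in a different form.

Section \ref{sec-det} contains the deterministic tools. In Section
\ref{sec-prob} we prove the two cancellation estimates, and in Section
\ref{sec-dos} we apply them to the density of states.

\section{Schr\"odinger operators with absorbing potentials}\label{sec-det}

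\subsection{Definitions and notation}

Throughout, $d\geq3$, $\eta=\Im z$ and $|z|\leq K_0:=|a|+|b|+2d+1$. We write
$\|\psi\|_A$ for the norm in $\ell^2(A)$, and $\Im M=(M-M^*)/2i$ for a matrix.

For a finite set $A\subset\Z^d$ let $A^+$ be the set of sites at sup-distance at
most $1$ from $A$. We call $A^+\setminus A$ the \emph{collar}. Let $H_A$ be the
restriction of $\Delta+V$ to $A^+$, \emph{where $V$ is redefined to be $-i$ on
the collar}. Functions on $A^+$ are extended by zero. We fix $x_0\in\Z^d$ and set
\[
G_A=(H_A-z)^{-1}(0,x_0),
\]
with $G_A=0$ if one of the two sites is not in $A^+$. No constant will depend on
$x_0$. Complex potentials are allowed, and the dissipation in a set $\Omega$ is
\[
\cD_\Omega(\psi)=\sum_{x\in\Omega}(\eta-\Im V(x))|\psi(x)|^2 .
\]
The total dissipation is $\cD(\psi)=-\Im\langle\psi,(H_A-z)\psi\rangle$. So
$|G_A|\leq1/\eta$ if $\Im V\leq0$ and $\eta>0$. Let $\partial\Omega$ be the set
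of endpoints of the bonds leaving $\Omega$. If $(H_A-z)\psi=0$ on
$\Omega\cap A^+$, summation by parts gives
\begin{equation}\label{flux}
|\cD_\Omega(\psi)|\leq C\|\psi\|^2_{\partial\Omega}.
\end{equation}

By (H), $\nu(I)\leq C|I|^\alpha$ for every interval $I$. Let $\nu_\kappa$ be the
convolution of $\nu$ with the Cauchy law of parameter $\kappa$. For $f$ bounded
and holomorphic near the closed lower half-plane, we have
\begin{equation}\label{cauchy}
\int f\,d\nu_\kappa=\int f(v-i\kappa)\,\nu(dv),\qquad
\|\nu-\nu_\kappa\|_{TV}\leq C\kappa^\alpha .
\end{equation}
Finally, let $f$ be holomorphic and bounded by $1$ on the polydisc of radius $r$
in $\C^n$, and let $|w_j|\leq\eps r$ with $\eps<1$. Schwarz's lemma in each
variable gives
\begin{equation}\label{schwarz}
\Big|\sum_{\sigma\in\{0,1\}^n}(-1)^{|\sigma|}
f(\sigma_1w_1,\ldots,\sigma_nw_n)\Big|\leq(2\eps)^n .
\end{equation}

\subsection{Estimate of the resolvent}

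\begin{lemma}\label{res}
There is a sequence $\Theta_n=e^{o(n)}$, $\Theta_n\geq1$, with the following
property. If the projection of $A$ on the first two coordinates has at most $n$
points and $V(A)\subset[a,b]$, then $\|(H_A-z)^{-1}\|\leq\Theta_n$ for
$\Im z\geq-1/\Theta_n$.
\end{lemma}

\textbf{Proof}. Let $\eta\geq0$ and $g=(H_A-z)\psi$. It is enough to prove
\begin{equation}\label{uc}
\|\psi\|\leq e^{o(n)}\big(\|g\|+\|\psi\|_{A^c}\big).
\end{equation}
Indeed $\|\psi\|^2_{A^c}\leq\cD(\psi)\leq\|g\|\|\psi\|$, so \eqref{uc} gives
$\|\psi\|\leq e^{o(n)}\|g\|$, and a Neumann series covers small negative $\eta$.

Normalize the bracket in \eqref{uc} to be $1$. For $p\in\Z^2$ let $m(p)$ be the
$\ell^2$ norm of $\psi$ on the fibre over $p$. Then $m\leq1$ outside a set of at
most $n$ points. The equation on the fibre over $p+e_1$ gives, for a constant
$K\geq1$,
\begin{equation}\label{cone}
m(p)\leq m(p+e_1+e_2)+m(p+e_1-e_2)+m(p+2e_1)+Km(p+e_1)+K .
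\end{equation}
In the coordinates $u=p_1+p_2$, $w=p_1-p_2$ these four steps are
$(2,0),(0,2),(2,2),(1,1)$. We call them up-steps and give them the weights
$1,1,1,K$. Exchanging $e_1$ and $e_2$ gives the same inequality for the
down-steps $(2,0),(0,-2),(2,-2),(1,-1)$.

Fix $\eps>0$, suppose that $m_*:=\max m\geq e^{\eps n}$ with $n$ large, and let
$A'=\{m>\sqrt{m_*}\}$. If $m(p)\geq2K$, some down-step decreases $m$ at most by
the factor $2K+6$. So from each point of $A'$ starts a chain of $L\geq c\eps n$
down-steps along which $m>1$.

Let $p^1,\ldots,p^D\in A'$ be strictly increasing in both $u$ and $w$. If the
$k$-th point of the chain from $p^i$ lies on the chain from $p^j$, then
$u(p^j)\leq u(p^i)+2k$ and $w(p^j)\geq w(p^i)-2k$, so $|i-j|\leq2k$. This point
therefore lies on at most $4k+1$ chains, and
\[
n\geq D\sum_{k=0}^L\frac1{4k+1}.
\]
Hence $D\leq D_n$, where $D_n=o(n)$.

In a path of up-steps, call a step special if it is $(1,1)$ or $(2,2)$, or if it
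differs from the previous one. The endpoints of every second special step are
strictly increasing in both coordinates. So a path inside $A'$ has at most
$2D_n$ special steps, and it has fewer than $n$ steps. The total weight of such
paths from a given point is at most
$4n\sum_{r\leq2D_n}\binom nr(4K)^r=e^{o(n)}$. Iterating \eqref{cone} from the
maximum until the path leaves $A'$, we get $m_*\leq e^{o(n)}\sqrt{m_*}$, a
contradiction. So $m_*\leq e^{o(n)}$, and \eqref{uc} follows from
$\|\psi\|^2\leq nm_*^2+1$. $\square$

\subsection{An observability criterion}

For a cube $\cC$ we denote by $\cC^*$ the concentric cube with three times its
side.

\begin{lemma}\label{obs}
Let $p>0$, let $\ell\geq\ell_0(p,d)$, and let $\cC$ be a cube of side $\ell^2$.
Tile $\cC^*$ by cubes of side $\ell$, and let $T\subset\cC^*$ contain a
proportion at least $p$ of every tile. Then for Lebesgue almost every
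$W\in\R^{\cC^*}$ there is $K<\infty$ such that
\begin{equation}\label{obsineq}
\|\psi\|_\cC\leq K\big(\|(\Delta+W)\psi\|_{\cC^*}+\|\psi\|_T\big)
\quad\mbox{for all }\psi:\Z^d\to\C .
\end{equation}
\end{lemma}

\textbf{Proof}. Consider the linear system $(\Delta+W)\psi=0$ on $\cC^*$,
$\psi=0$ on $T$, the unknowns being the values on $\cC^*$ and its neighbours. It
has maximal rank for $W$ in an open set of full measure. By linear algebra it is
enough to show that, for such $W$, the real solutions vanish on $\cC$.

If one does not, it extends locally to a smooth family of solutions $\psi_W$.
Passing to a smaller open set, we may assume that the support $U$ of $\psi_W$ is
constant and meets $\cC$. For $0\leq k\leq\ell^2$ let $\cC_k$ be the
$k$-neighbourhood of $\cC$ in the sup-distance. Let $u_k=|U\cap\cC_k|$, and let
$b_k$ be the number of bonds inside $\cC_k$ which join $U$ to its complement.

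For $k<\ell^2$, the restriction of $\psi_W$ to $\cC_{k+1}$ belongs to the space
$Z_k$ of real functions $\phi$ supported in $U\cap\cC_{k+1}$ such that
$\Delta\phi=0$ on $\cC_k\setminus U$. At least $cb_k$ of these constraints are
nontrivial and have disjoint supports, so $\dim Z_k\leq u_{k+1}-cb_k$. On the
other hand $W=-\Delta\psi_W/\psi_W$ on $U\cap\cC_k$. So a smooth map defined on
an open subset of $Z_k$ covers an open subset of $\R^{u_k}$, and
$\dim Z_k\geq u_k$. Thus $u_{k+1}-u_k\geq cb_k$.

Since $U\cap T=\emptyset$, the isoperimetric inequality in each tile gives
$b_k\geq cp\,u_{j\ell}/\ell$ for $k\geq j\ell$. Summing over $\ell$ values of
$k$, we obtain $u_{(j+1)\ell}\geq(1+cp)u_{j\ell}$. Hence
$(1+cp)^\ell\leq(3\ell^2)^d$, which is false for large $\ell$. $\square$

\subsection{Creating absorption by averaging}

Let $\mathcal R=[-3,3]+i[-1,0]$ and, for $0<\varrho\leq1/4$,
\[
\cX_\varrho=\{(v,t):\Im v\leq0,\ t\in\mathcal R\}\cup
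\{(v,t):|v|\geq\varrho,\ t\in[-3,3]-i\}\subset\C^2 .
\]
Fix a smooth probability density $\chi$ supported in $(-1,1)$. For
$0<\delta\leq e^{-2}$ let $\omega$ be the convolution of the uniform law on
$[-1,1]$ with the centered Gaussian density of variance $1/\log(1/\delta)$. It
is an entire function, with $0\leq\omega\leq1/2$ on $\R$ and
$\int_{-3}^3\omega\geq1/2$. Moreover $|\omega|\leq1/\delta$ on $\mathcal R$ and
$|\omega|\leq\delta$ on the vertical sides of $\mathcal R$. Let $Sf$ be the mean
of $f$ over $[-1,1]\times[-3,3]$ and set
\[
Df=\int_{-1}^1\int_{-3}^3\big(f(v,t)-f(v-i\kappa,t)\big)\chi(v)\omega(t)\,dt\,dv .
\]

\begin{lemma}\label{key}
For every $\beta>0$ there are $\varrho,c_0>0$ such that the following holds. Let
$0<\eps\leq1$, $0<\delta\leq e^{-2}$ and $\kappa=c_0\eps\delta^\beta$. Then
$\cL=S+\eps^{-1}D$ satisfies
\[
|\cL f|\leq(1+9\delta/\eps)\sup_{\cX_\varrho}|f|
\]
for every $f$ which is holomorphic near $\cX_\varrho$.
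\end{lemma}

\textbf{Proof}. Let $|f|\leq1$. Multiplying $f$ by a phase, we only have to
bound $\Re\cL f$. Set $F=1-f$, so that $|F|\leq2$ and $\Re F\geq0$, and let
$s_0=\Re SF$. The function
\[
\Phi(v)=\int_{-3}^3F(v,t-i)\,\omega(t-i)\,dt
\]
is holomorphic and bounded by $12/\delta$ on
$\{\Im v\leq0\}\cup\{|v|\geq\varrho\}$, hence also at infinity. By Cauchy's
theorem on $\mathcal R$,
\begin{equation}\label{shift}
\Big|\Phi(v)-\int_{-3}^3F(v,t)\omega(t)\,dt\Big|\leq4\delta\qquad(\Im v\leq0).
\end{equation}
In particular $\int_{-1}^1|\Re\Phi|\leq6s_0+8\delta$.

We extend this bound to the rest of the real line. The function
$\Psi(y)=\frac12\big(\Phi(1/y)+\overline{\Phi(1/\bar y)}\big)$ is holomorphic
and bounded by $12/\delta$ for $|y|<1/\varrho$, and it equals $\Re\Phi(1/y)$ for
real $y$. Let $k$ be the least integer with $(2\varrho)^k\leq\delta^2$. On
$[-2,2]$, $\Psi$ differs by at most $24\delta$ from its Taylor polynomial $P$ of
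degree less than $k$. Expanding $P$ in the Legendre polynomials of $[1,2]$ gives
$\sup_{[-1,1]}|P|\leq C_*^k\int_1^2|P|$, with an absolute constant $C_*$. For
$\varrho$ small we have $C_*^k\leq C_*\delta^{-\beta}$. So
$|\Re\Phi|\leq C\delta^{-\beta}(s_0+\delta)$ outside $[-1,1]$, and
\[
\int_\R\frac{|\Re\Phi(u)|}{1+u^2}\,du\leq C\delta^{-\beta}(s_0+\delta).
\]
For $\Im\zeta<0$ we have
$\Phi'(\zeta)=\frac i\pi\int\Re\Phi(u)(u-\zeta)^{-2}du$. Integrating by parts
twice,
\[
\Big|\int\frac{\chi(v)\,dv}{(u-v+iy)^2}\Big|\leq\frac C{1+u^2},\qquad0<y\leq1 .
\]
Together with \eqref{shift} this gives
$|Df|\leq C\kappa\delta^{-\beta}(s_0+\delta)+8\delta$. If $c_0$ is small then
$|Df|\leq\eps s_0+9\delta$, and
$\Re\cL f\leq(1-s_0)+s_0+9\delta/\eps$. $\square$

\section{Cancellations for random potentials}\label{sec-prob}

\subsection{The reference law}

Let $R$ be a power of $2^{16}$. We tile $\Z^d$ by the $R$-cubes obtained by
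translating $Q_0=[-R/2,R/2)^d$. All smaller tilings below have dyadic sides and
refine this one. A finite set $X$ of $R$-cubes is identified with its union, and
for an $R$-cube $Q$ we set
\[
\nabla_QG_X=G_{X\cup Q}-G_{X\setminus Q}.
\]

\begin{proposition}\label{ref}
Let $E\in[a-2d,b+2d]$ and $\eps>0$. There are $R$ and $r\in(0,1/2)$ with the
following property. Let $Q_1,\ldots,Q_n$ be $R$-cubes such that the sets $Q_j^*$
are at mutual distance at least $R$ and contain neither $0$ nor $x_0$. For every
$X$, every real potential outside $\bigcup Q_j^*$, and $|z-E|\leq r$ with
$\eta>0$,
\[
\Big|\int\nabla_{Q_1}\cdots\nabla_{Q_n}G_X\prod_{x\in\bigcup Q_j^*}\nu(dV(x))\Big|
\leq\eps^n/\eta .
\]
\end{proposition}

\textbf{Proof}. Set $r=\gamma=R^{-(d+1)/\alpha}$. Constants do not depend on
$R$, and $o(1)$ refers to $R\to\infty$.

\emph{Step 1: reduction to one cube.} Fix $Q=Q_j$. Let $H^0$ and $H^1$ be the
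restrictions to $Q^*$ of $H_{X\setminus Q}$ and $H_{X\cup Q}$. The \emph{rim} is
the set of sites of their domain which have a neighbour outside $Q^*$; it is the
same for both. Let $M^\sigma$ be the block of $(H^\sigma-z)^{-1}$ on the rim. By
Schur's formula, $G_X$ is an entry of the inverse of
\[
H_{\rm out}-z-\sum_j\Delta M_j\Delta ,
\]
where $H_{\rm out}$ does not depend on which of the $Q_j$ belong to $X$. This
entry is bounded by $1/\eta$ whenever all $\Im M_j\geq0$.

Call a potential on $Q^*$ \emph{admissible} if $M^0,M^1$ exist and have
nonnegative imaginary parts. Call it \emph{screening} if moreover
$\Im M^0\geq c\gamma$ and $\|M^1-M^0\|\leq\gamma^2$. In that case
$M^0+s(M^1-M^0)$ has nonnegative imaginary part for $|s|\leq c/\gamma$. So if
the potential is admissible on all the $Q_j^*$ and screening on $k$ of them,
\eqref{schwarz} gives
\[
|\nabla_{Q_1}\cdots\nabla_{Q_n}G_X|\leq2^n(C\gamma)^k/\eta .
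\]
We shall write the average over $Q^*$ as a superposition of functionals, of
total weight at most $2$. Each functional will be bounded by twice the supremum
over a family of admissible potentials, and the families which contain a
non-screening potential will have weight $o(1)$. Applying this to the $n$ cubes
in turn gives the bound $o(1)^n/\eta$, as required.

By \eqref{cauchy} we may replace $V$ by $V-i\gamma$ on $Q^*$. The error is a
signed measure of total variation $O(R^d\gamma^\alpha)=o(1)$ on real, hence
admissible, potentials. From now on $-i\gamma$ is included in $H^\sigma$ and in
$\cD$, but not in the notation $V$.

\emph{Step 2: a criterion for screening.} Consider a potential which is bounded
by a constant on the rim, and functions $\psi$ such that $g=(H^\sigma-z)\psi$ is
supported on the rim. Suppose that $Q^*$ is tiled by blocks and that
\begin{equation}\label{blockpos}
\cD_B(\psi)\geq\gamma\|\psi\|_B^2\quad\mbox{for every block }B .
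\end{equation}
Then $H^\sigma-z$ is invertible and
$\Im\langle g,M^\sigma g\rangle=\cD(\psi)\geq\gamma\|\psi\|^2\geq c\gamma\|g\|^2$.
So the potential is admissible. Also $\cD(\psi)\leq\|g\|^2/\gamma$.

Suppose in addition that there are unions of blocks
$Q^+\subset\Omega_1\subset\cdots\subset\Omega_k\subset Q^*$, away from the rim,
with $k\geq cR^{1/2}$ and
\begin{equation}\label{shell}
\|\psi\|^2_{\partial\Omega_i}\leq CR^{1/4}\,
\cD_{\Omega_{i+1}\setminus\Omega_{i-1}}(\psi),\qquad1<i<k .
\end{equation}
The numbers $a_i=\cD_{\Omega_i}(\psi)$ increase with $i$, and by \eqref{flux}
$a_{i-1}\leq a_i\leq CR^{1/4}(a_{i+1}-a_{i-1})$. So they grow geometrically and,
for large $R$,
\[
\|\psi\|_{\partial\Omega_2}^2\leq CR^{1/4}a_3\leq e^{-cR^{1/4}}\|g\|^2 .
\]
Let $\psi^0,\psi^1$ be the solutions for $\sigma=0,1$, with sources $g^0,g^1$.
The two operators coincide outside $\Omega_2$, so Green's identity there gives
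\[
|(g^0)^T(M^1-M^0)g^1|\leq C\|\psi^0\|_{\partial\Omega_2}\|\psi^1\|_{\partial\Omega_2}.
\]
Hence the potential is screening for large $R$.

We shall use the following bound, which holds at a site $x$ away from the rim
where the potential of $H^\sigma$ has not been modified otherwise:
\begin{equation}\label{defect}
|(\Delta+V-E)\psi(x)|\leq2\gamma|\psi(x)|
+C\sum_{y\ {\rm in\ the\ collar},\ |y-x|\leq1}|\psi(y)| .
\end{equation}
Here $V$ is the real random potential, sampled on the whole of $Q^*$.

\emph{Step 3: the edges.} Let $E=a-2d$; the case $E=b+2d$ is symmetric. The
blocks are single sites, so \eqref{blockpos} is clear. Tile $Q^*$ by cubes of
side $R^{1/16}$. With probability $1-o(1)$, each of them has a fixed positive
proportion of sites where $V\geq(a+b)/2$. The operator $2d+\Delta$ is conjugate
to $2d-\Delta$ by a change of signs. So Poincar\'e's inequality in each tile
gives $\Delta+V-E\geq cR^{-1/8}$ on $\ell^2(Q^*)$.

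Let $\Omega_i$ be the $iR^{1/2}$-neighbourhood of $Q$, for
$1\leq i\leq R^{1/2}/2$. Let $\Omega'$ be the shell between the distances
$(i\pm\frac12)R^{1/2}$ from $Q$. The Combes--Thomas estimate \cite{CT} says that
if a restriction of $\Delta+V-E$ has a spectral gap $\lambda\leq1$ at $0$, the
kernel of its inverse is bounded by $C\lambda^{-1}e^{-c\lambda|x-y|}$. On
$\Omega'$ it gives
\[
\|\psi\|_{\partial\Omega_i}\leq CR^{1/8}\|(\Delta+V-E)\psi\|_{\Omega'}
+e^{-cR^{3/8}}\|\psi\|_{\Omega_{i+1}\setminus\Omega_{i-1}} .
\]
The dissipation is at least $\gamma$ at every site and at least $1$ on the
collar. So \eqref{shell} follows from \eqref{defect}.

\emph{Step 4: a resonant block.} From now on $a-2d<E<b+2d$. Choose
$k\in2\pi\mathbb Q$, with odd denominator, such that $E-2d\cos k\in(a,b)$. The
periodic function $u(x)=\cos(k\sum x_i)$ does not vanish, and
$\Delta u=2d\cos k\cdot u$. For $s>0$ set
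\[
\varphi_\infty(x)=u(x)e^{-s|x|_1},\qquad W=E-\Delta\varphi_\infty/\varphi_\infty .
\]
Then $W=E-2d\cos k+O(s)$. We fix $s$ and $a_0>0$ so that $W+[-a_0,a_0]$ stays in
a compact subinterval of $(a,b)$.

Given $\tau\in(0,a_0/4)$, take a large dyadic cube $B$ with $0$ in its middle,
and let $B'=B\setminus\{0\}$. Let $\varphi$ be the restriction of
$\varphi_\infty$ to the sites of $B$ which have no neighbour outside $B$. If $B$
is large, $(\Delta+W-E)\varphi$ is supported in $B'$ and has norm at most
$\tau$. Consider on $B$ the potentials
\begin{equation}\label{trap}
V(0)=W(0)+a_0v,\qquad V(y)=W(y)+\tau(\xi_y+t)\quad(y\in B'),
\end{equation}
with $\xi_y\in[-1,1]$ and $(v,t)\in\cX_\varrho$. Here $\varrho$ comes from Lemma
\ref{key} with $\beta=1/(4d+4)$.

We claim that \eqref{blockpos} holds on $B$ if $\tau$ is small and
$2\gamma\leq\tau$. This is clear if $\Im v\leq0$. Otherwise $|v|\geq\varrho$ and
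$\Im t=-1$. Pair the equation $(\Delta+V-i\gamma-z)\psi=0$ with $\varphi$. If
$2\tau\leq a_0\varrho$, we obtain $|v\psi(0)|\leq C_1\tau\|\psi\|_{B'}$, where
$C_1$ depends on $a_0$ and $\|\varphi_\infty\|$ but not on $\tau$. Then
\[
a_0\Im v\,|\psi(0)|^2\leq a_0C_1^2\tau^2\varrho^{-1}\|\psi\|^2_{B'}
\leq\tau\|\psi\|^2_{B'}
\]
for small $\tau$. So the absorption on $B'$ compensates the negative term at
$0$, which proves the claim. We fix such $\tau$ and $B$.

\emph{Step 5: the superposition.} Let $\delta=R^{-d-1}$, let $\eps_1$ be a small
constant, and let $\kappa=c_0\eps_1\delta^\beta=c_0\eps_1R^{-1/4}$. In
\eqref{trap} take $\xi$ uniformly distributed. Let $\nu_1$ be the measure on
$\R^B$ obtained by giving $(v,t)$ the density $\chi(v)\omega(t)1_{|t|\leq3}$,
and $\nu_2$ the one obtained from $S$. Their densities are bounded uniformly in
$\delta$, and they are supported where $\rho$ is bounded below. So there is
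$p>0$, independent of $\delta$ and $\eps_1$, such that
\[
\nu^{\otimes B}=\nu_0+p\,\nu_1+p\,\eps_1\nu_2,\qquad\nu_0\geq0 .
\]
Tile $Q^*$ by translates of $B$. This decomposition gives independent types
$0,1,2$ to the blocks, jointly with a real potential $V$ of law
$\nu^{\otimes Q^*}$.

By the definition of $D$, the average is unchanged if we do two things at once:
replace $v$ by $v-i\kappa$ in the blocks of type 1, and replace the mean $S$ by
$\cL=S+\eps_1^{-1}D$ in the blocks of type 2. Condition on the types and on all
the variables except the pairs $(v,t)$ of type 2. By Steps 2 and 4, the
potential is admissible when all these pairs lie in $\cX_\varrho$. The integrand
is thus a rational function of the pairs, without poles on the product of the
sets $\cX_\varrho$. Since $\cL$ is a measure with compact support in
$\cX_\varrho$, Lemma \ref{key} applies to one pair after another. The resulting
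functional has norm at most $(1+9\delta/\eps_1)^{(3R)^d}\leq2$ for large $R$.

It remains to prove \eqref{shell} with probability $1-o(1)$. Let $T$ be the set
of centres of the blocks of type 1. Tile $Q^*$ by cells of side $\ell^2$. A cell
$\cC$ with $\cC^*\subset Q^*$ is \emph{good} if $\cC^*$ contains no block of
type 2 and \eqref{obsineq} holds with $V-E$, $T\cap\cC^*$ and a given constant
$K$. Type 1 has probability at least $p/2$. By Lemma \ref{obs} and Hoeffding's
inequality, the probability that a cell is bad can be made as small as we like,
uniformly in $R$: choose $\ell$ large, then $K$ large, then $\eps_1$ small.

These events have a finite range of dependence. Form clusters from the cells
which are bad or touch a bad cell, two cells being linked if they touch. With
probability $1-o(1)$, all clusters have diameter at most $R^{1/4}$. For
$1\leq i\leq R^{1/2}/2$, let $\Omega_i$ be the $iR^{1/2}$-neighbourhood of $Q$
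together with the clusters which meet it. Then $\partial\Omega_i$ is covered by
good cells. Near a good cell, \eqref{defect} holds with the additional term
$a_0\kappa1_T(x)|\psi(x)|$, and the dissipation is at least $a_0\kappa$ at the
sites of $T$ where $\psi\neq0$. So by \eqref{obsineq}, $\|\psi\|_\cC^2$ is at
most $C/\kappa$ times the dissipation within distance $1$ of $\cC^*$, counted
outside the blocks of type 2. These blocks contribute nonnegative amounts by
\eqref{blockpos}. Summing over the cells gives \eqref{shell}, whatever the pairs
$(v,t)\in\cX_\varrho$ are. $\square$

\subsection{The discretization error}

Suppose that each site $x$ of a finite set $A$ carries a measure
$m_x\in\{\mu,\nu,\mu-\nu\}$. We say that $x$ is \emph{marked} if $m_x=\mu-\nu$.

\begin{proposition}\label{disc}
For every $\eps>0$ there is $h>0$ with the following property. Let $\mu$ be
$h$-close to $\nu$ and $0<\eta\leq1$. Let $o_1,\ldots,o_n$, $n\geq1$, be sites
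at mutual distance greater than $6$. Suppose that each $o_j$ has a marked
neighbour, and either lies outside $A$ or carries $\nu$. Then
\[
\Big|\int G_A\prod_{x\in A}m_x(dV(x))\Big|\leq
2^{\#\{{\rm marked\ sites}\}}\,\eps^n\eta^{-2}.
\]
\end{proposition}

\textbf{Proof}. It is enough to obtain $(C\eps)^{cn}$ in place of $\eps^n$, with
$c,C$ depending only on $d$. Set $\theta=1/12$. We choose parameters
$\kappa,L,q,T,h$ in this order.

\emph{Step 1: absorbing stars.} The star $B_j$ consists of $o_j$ and its
neighbours. In the stars we write $\mu=\nu+(\mu-\nu)$, and then
$\nu=\nu_\kappa+(\nu-\nu_\kappa)$. This produces at most $C^n$ terms. If at
least half of the stars contain a factor $\nu-\nu_\kappa$, the term is small
enough for small $\kappa$, by \eqref{cauchy} and $|G_A|\leq1/\eta$.

In the other terms we keep only the stars without such a factor, and we denote
their number by $n$ again. By \eqref{cauchy}, each site of $B_j\cap A^+$ is now
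either marked or has a bounded potential with $\Im V\leq-\kappa$. The second
case occurs at $o_j$. Let $Y$ be the set of marked sites in these stars, so that
$n\leq|Y|\leq2dn$. Let $Z$ be the set of their neighbours outside $Y$. We fix
the potential outside $Y\cup Z$, and at the sites of $Z$ where
$\Im V\leq-\kappa$. The measures at the remaining sites of $Z$ are dominated by
$\mu+\nu$.

By Schur's formula, the block of $(H_A-z)^{-1}$ on $Y$ is
$(V_Y+\Sigma)^{-1}$, where
\[
\Sigma=\Delta_Y-z-\Delta K_Z^{-1}\Delta=\Xi-i\Gamma .
\]
Here $K_Z^{-1}$ is the block on $Z$ of the resolvent with $Y$ removed. The
matrices $\Xi$ and $\Gamma>0$ are real symmetric and do not depend on $V_Y$. If
$\psi\in\C^Y$ is extended as a solution outside $Y$, then
$\langle\psi,\Gamma\psi\rangle=\eta\|\psi\|^2_Y+\cD_{Y^c}(\psi)$. The equation
at $o_j$ bounds $|\sum_{y\in Y\cap B_j}\psi(y)|$ by
$C\|\psi\|_{B_j\setminus Y}$. Let $P$ be the orthogonal projection on the span
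of the $n$ vectors $1_{Y\cap B_j}$. We have shown that
\begin{equation}\label{proj}
\|P\psi\|^2\leq C\kappa^{-1}\langle\psi,\Gamma\psi\rangle .
\end{equation}

\emph{Step 2: $\Sigma$ is bounded up to a small rank.} We have
$K_Z=V_Z+\Sigma'$, with $\Sigma'$ fixed and $\Im\Sigma'<0$. Suppose first that
the remaining potentials on $Z$ have law $\nu$, and let $K_*$ be the matrix in
which they are replaced by $-i$. Then $\|K_*^{-1}\|\leq1/\kappa$ and
$\|K_ZK_*^{-1}\|\leq C/\kappa$. So if $K_Z$ has $k$ singular values below
$2\delta$,
\[
|\det K_Z/\det K_*|\leq(C/\kappa)^{|Z|}\delta^k .
\]
Pass from $K_*$ to $K_Z$ one site at a time. Each step divides the determinant
by $(-i-w)/(V(x)-w)$, where $w$ depends only on the earlier sites. This ratio is
at most $1+C/|V(x)-w|$ in modulus. Since $\nu(I)\leq C|I|^\alpha$, we get
$\E|\det K_*/\det K_Z|^{\alpha/2}\leq C^{|Z|}$. By Markov's inequality, the
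probability that $k\geq\theta n$ is at most
$(C/\kappa)^{Cn}\delta^{\alpha\theta n/2}$. We fix $\delta$ so that this is at
most $\eps^n$.

Under the coupling of $\mu$ and $\nu$, singular values move by at most
$h\leq\delta$. So, outside a set of total variation $(C\eps)^n$, $K_Z$ has at
most $\theta n$ singular values below $\delta$. On the exceptional set we use
$|G_A|\leq1/\eta$. Outside it we fix $V_Z$. Then $\Sigma$ is the sum of a matrix
of norm at most $L=L(\delta)$ and a matrix of rank at most $\theta n$. So each
of $\Xi,\Gamma$ has at most $2\theta n$ eigenvalues of modulus greater than $L$.
Let $\mathcal W\subset\R^Y$ be the sum of the corresponding eigenspaces, so that
$\dim\mathcal W\leq4\theta n$. Let $\Xi_0,\Gamma_0$ be the remaining spectral
parts of $\Xi,\Gamma$.

\emph{Step 3: revealing the resonant sites.} Let $(V^0(y),V^1(y))$, $y\in Y$, be
independent couplings of $\nu$ and $\mu$ with $|V^1-V^0|\leq h$. Up to a sign,
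the integral over $V_Y$ is the expectation of
\begin{equation}\label{alt}
\sum_{\sigma\in\{0,1\}^Y}(-1)^{|\sigma|}G_A\big((V^{\sigma_y}(y))_{y\in Y}\big).
\end{equation}
For fixed $V^0,V^1$ we partition $\{0,1\}^Y$ into subcubes by reading the bits
$\sigma_y$ one at a time. At a given stage let $J$ be the set of read sites and
$U=Y\setminus J$. Let $V^J$ be equal to $V^{\sigma_y}(y)$ on $J$ and to $V^0$ on
$U$, and set
\[
K_J=V^J+\Sigma,\qquad
q_J(\psi)=\|K_J\psi\|^2+\langle\psi,\Gamma\psi\rangle+h^2\|\psi\|_U^2 .
\]
Each site has a load, which is initially $0$. We stop if
\begin{equation}\label{stop}
\|\psi\|_U^2\leq Tq_J(\psi)\quad\mbox{for all }\psi\in\C^Y .
\end{equation}
Otherwise we choose a vector violating \eqref{stop}. We take a multiple $\psi$
of it, possibly zero, and add $|\psi(y)|^2$ to the load of every $y\in U$. The
multiple is chosen so that the largest load in $U$ becomes exactly $T$. We then
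read one site of $U$ with load $T$, and continue.

Consider a final subcube with $|U|\geq\theta n$. Let $T\geq1$ and
$12Th\leq1$. If $g$ is supported in $U$ and $\psi=K_J^{-1}g$, then
$\langle\psi,\Gamma\psi\rangle\leq\|g\|\|\psi\|_U$. So \eqref{stop} gives
$\|\psi\|_U\leq3T\|g\|$, that is, the block of the resolvent on $U$ has norm at
most $3T$. By the resolvent identity, $G_A$ remains holomorphic and bounded by
$2\eta^{-2}$ when the potentials on $U$ are moved by complex numbers of modulus
at most $1/(6T)$. By \eqref{schwarz}, the subcube contributes at most
$2\eta^{-2}(12Th)^{\theta n}$ to \eqref{alt}. There are at most $2^{|Y|}$
subcubes, so their total is small enough if $h$ is small.

\emph{Step 4: long runs are unlikely.} We show that the probability of having a
final subcube with $|U|<\theta n$ is at most $\eps^n$. Since \eqref{alt} is
bounded by $2^{|Y|}/\eta$, this will end the proof.

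Let $\psi_1,\psi_2,\ldots$ be the vectors used to reach such a subcube, and let
$J_i,U_i$ be the sets at the corresponding stages. The matrix $K_J-K_{J_i}$ is
diagonal, supported in $U_i$ and bounded by $h$. Since no load exceeds $T$,
\[
\sum_i\big(\|K_J\psi_i\|^2+\langle\psi_i,\Gamma\psi_i\rangle\big)
\leq2\sum_iq_{J_i}(\psi_i)\leq\frac2T\sum_i\|\psi_i\|^2_{U_i}\leq2|Y| .
\]
Also $\sum_i|\psi_i(y)|^2\geq T$ for $y\in J$. Take independent standard complex
Gaussian variables $\zeta_i$ and set $\psi=\sum\zeta_i\psi_i$, $\phi=\Re\psi$,
$u=\phi-P\phi$. For $y\in J$, $\phi(y)$ is Gaussian with variance at least
$T/2$. We have
\[
(V^J+\Xi_0)u=e+w,\qquad w\in\mathcal W,\qquad
e=\Re(K_J\psi+i\Gamma_0\psi)-(V^J+\Xi_0)P\phi .
\]
By \eqref{proj} and $\|\Gamma_0\psi\|^2\leq L\langle\psi,\Gamma\psi\rangle$, the
mean of $\|e\|^2+\|P\phi\|^2$ is at most $C(\kappa,L)n$.

Call $y$ regular if $|e(y)|\leq T^{1/8}$, $|P\phi(y)|\leq T^{1/8}$ and
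$|\phi(y)|\geq2T^{1/4}$. The mean number of non-regular sites in $J$ is at most
$C(\kappa,L)nT^{-1/4}\leq\theta n$, for large $T$. So for some realization all
but $2\theta n$ sites of $Y$ are regular. Set $f=w-\Xi_0u$. At a regular site
$|u(y)|\geq T^{1/4}$, and
\begin{equation}\label{tuned}
|V^0(y)-f(y)/u(y)|\leq T^{-1/8}+h .
\end{equation}
The pair $(u,f)$ belongs to a real vector space which does not depend on
$V^0,V^1$ and has dimension $D\leq|Y|-n+4\theta n$.

Divide $\R$ into $q\geq2$ intervals of $\nu$-measure $1/q$, with endpoints
$t_1,\ldots,t_{q-1}$. For $u(y)\neq0$, the interval containing $f(y)/u(y)$ is
determined by the signs of the $q|Y|$ linear forms $u(y)$ and $f(y)-t_iu(y)$.
An arrangement of $q|Y|$ hyperplanes in $\R^D$ has at most
\[
\sum_{i\leq D}2^i\binom{q|Y|}i\leq q^De^{2|Y|}
\]
faces of all dimensions. Fix a face and a set of regular sites. If $T$ is large
and $h$ is small, depending on $q$, then \eqref{tuned} confines each of these
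$V^0(y)$ to a fixed set of $\nu$-measure at most $2/q$. So the probability in
question is at most
\[
q^De^{2|Y|}\,2^{|Y|}\,(2/q)^{|Y|-2\theta n}\leq C^nq^{-n+6\theta n}=C^nq^{-n/2},
\]
where $C$ depends only on $d$. It is enough to take $q$ large. $\square$

\section{Regularity of the density of states}\label{sec-dos}

Two $R$-cubes are adjacent if they touch, possibly at a corner. We call a finite
set $X$ of $R$-cubes a \emph{droplet} if it contains $Q_0$ and both $X$ and its
complement are connected. Its \emph{contour} $\gamma(X)$ is the set of cubes of
$X$ adjacent to the complement.

We use the following result of Tim\'ar \cite{Ti}. In a graph whose cycle space
is generated by triangles, let $\mathcal A$ be a connected set. Then the
neighbours of $\mathcal A$ which lie in a given component of its complement form
a connected set. This applies to the adjacency graph of the cubes, with
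$\mathcal A=X^c$, and shows that $\gamma(X)$ is connected. A contour of $n$
cubes determines $X$ and contains a cube within $n$ steps of $Q_0$. So there are
at most $C_d^n$ droplets with $|\gamma(X)|=n$, and their diameter is at most
$Rn$. We set
\[
F_X(z)=\E\Big(\prod_{Q\in\gamma(X)}\nabla_Q\Big)G_X(z),
\]
where the expectation is with respect to $\mu$.

\begin{proposition}\label{contour}
\textbf{A.} If $\Lambda$ is a box of $R$-cubes containing $Q_0$, then
$\E G_\Lambda=\sum_{X\subset\Lambda}F_X$, the sum being over droplets.

\textbf{B.} For $E\in[a-2d,b+2d]$ and $\eps>0$ there are $R,r,h,C$ such that, if
$\mu$ is $h$-close to $\nu$, $|z-E|\leq r$ and $\eta>0$, then
\[
|F_X(z)|\leq C\eta^{-2}\eps^{|\gamma(X)|}\quad\mbox{for every droplet }X .
\]
\end{proposition}

\textbf{Proof}. \textbf{A.} For a finite set $Y$ of cubes let
$g_Y=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}G_{Y'}$, so that
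$G_\Lambda=\sum_{Y\subset\Lambda}g_Y$. The number $G_{Y'}$ depends only on the
component of $Q_0$ in $Y'$, and it vanishes if $Q_0\notin Y'$. So $g_Y=0$ unless
$Y$ is connected and contains $Q_0$. For such $Y$, the complement of the
infinite component of $Y^c$ is a droplet. It equals a given droplet $X$ if and
only if $\gamma(X)\subset Y\subset X$. Finally
$\sum_{\gamma(X)\subset Y\subset X}g_Y=\big(\prod_{Q\in\gamma(X)}\nabla_Q\big)G_X$.

\textbf{B.} Let $n=|\gamma(X)|$. Take $R,r$ from Proposition \ref{ref} with a
small parameter $\eps_1$, and then $h$ from Proposition \ref{disc} with a small
parameter $\eps_2$. We can select $n'$ cubes $Q_j\in\gamma(X)$, with
$c_dn-2\leq n'\leq n$, which satisfy the conditions of Proposition \ref{ref}. On
each $Q_j^*$ we write
\[
\mu^{\otimes Q_j^*}=\nu^{\otimes Q_j^*}
+\big(\mu^{\otimes Q_j^*}-\nu^{\otimes Q_j^*}\big),
\]
and we consider the $2^{n'}$ resulting terms.

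Suppose that the first summand occurs at least $n'/2$ times. We apply
Proposition \ref{ref} to these cubes, and expand the other differences
$\nabla_Q$. The term is at most $4^n\eps_1^{n'/2}/\eta$.

Otherwise we expand all the differences $\nabla_Q$. We also expand each second
summand into products of $\nu$ and $\mu-\nu$ with at least one marked site. We
obtain at most $2^n2^{(3R)^dn}$ integrals of functions $G_A$, $A\subset X$, each
with at most $(3R)^dn$ marked sites. Such an integral vanishes if a marked site
lies outside $A$. If not, at least $n'/2$ of the sets $Q_j^*$ contain both a
marked site and a site outside $A$, because $Q_j\in\gamma(X)$. Each of them then
contains an unmarked site $o_j$ with a marked neighbour, and $o_j$ carries $\nu$
or lies outside $A$. By Proposition \ref{disc}, the term is at most
$2^n4^{(3R)^dn}\eps_2^{n'/2}\eta^{-2}$.

It remains to choose $\eps_1$ small depending on $\eps$ and $d$, and then
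$\eps_2$ small depending also on $R$. $\square$

We can now prove the main result.

\begin{theorem}\label{main}
Let $d\geq3$ and let $\nu$ satisfy (H). There is $h>0$ such that A and B hold
for all the laws $\mu$ on $[a,b]$ which are $h$-close to $\nu$.

\textbf{A.} There are constants $c>0$ and $C_k$, independent of $\mu$, such that
\[
|\partial_z^k\overline G_\mu(x;z)|\leq C_ke^{-c|x|},\qquad
k\geq0,\quad x\in\Z^d,\quad\Im z>0 .
\]

\textbf{B.} $\cN_\mu\in C^\infty(\R)$, and each of its derivatives depends
continuously on $\mu$, from the weak topology to the uniform one.

\textbf{C.} The laws on $[a,b]$ with $\cN_\mu\in C^\infty(\R)$ contain a weakly
open and dense set. They include the uniform law on $N$ equally spaced points of
$[a,b]$, for every $N\geq N_0(d,b-a)$.
\end{theorem}

\textbf{Proof}. \textbf{A.} Fix $E\in[a-2d,b+2d]$, and apply Proposition
\ref{contour} with $\eps$ such that $C_d\sqrt{2\eps}\leq1/4$. Let $X$ be a
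droplet with $|\gamma(X)|=n$. Every line parallel to $e_3$ which meets $X$ also
meets $\gamma(X)$. So the projection of $X$ on the first two coordinates has at
most $R^2n$ points. This is the only place where $d\geq3$ is needed. By Lemma
\ref{res}, $F_X$ is holomorphic and bounded by $2^n\Theta$ for
$\Im z>-1/\Theta$, where $\Theta=\Theta_{R^2n}=e^{o(n)}$.

Let $|z-E|\leq r/2$, $\eta\geq0$ and $s=\min(r,1/\Theta)/16$. If $\eta\geq s$,
we use Proposition \ref{contour} and Cauchy's estimate on the disc of centre $z$
and radius $s/2$. If $\eta<s$, let $M(t)$ be the maximum of $|F_X|$ on the disc
of centre $\Re z+is$ and radius $t$. Then $M(s/2)\leq Cs^{-2}\eps^n$ and
$M(8s)\leq2^n\Theta$. Hadamard's three circles theorem gives
$M(2s)\leq(M(s/2)M(8s))^{1/2}$, and we apply Cauchy's estimate with radius $s$.
In both cases
\begin{equation}\label{deriv}
|F_X^{(k)}(z)|\leq C_k\,s^{-k-2}(2\eps)^{n/2}.
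\end{equation}
Since $s^{-1}=e^{o(n)}$, the sum of \eqref{deriv} over the droplets with
$|\gamma(X)|=n$ is at most $C_k'2^{-n}$. Moreover $F_X=0$ unless
$x_0\in X^+$, which requires $n\geq|x_0|_\infty/R-1$.

For $\eta>0$, $\E G_\Lambda$ tends to $\overline G_\mu(x_0;z)$ as $\Lambda$
increases to $\Z^d$, by strong resolvent convergence. So
$\overline G_\mu(x_0;\cdot)=\sum_XF_X$, and A holds for $|z-E|<r/2$. Finitely
many such discs cover $[a-2d,b+2d]$, and we take the smallest $h$. The remaining
points $z$ are at a positive distance from the spectrum, and there the
Combes--Thomas estimate applies.

\textbf{B.} By A, $\overline G_\mu(0;\cdot)$ extends smoothly to the closed
upper half-plane. It is the Stieltjes transform of $d\cN_\mu$. So $d\cN_\mu$ has
the smooth density $\pi^{-1}\Im\overline G_\mu(0;E+i0)$. Each $F_X^{(k)}$ is
weakly continuous in $\mu$, uniformly in $z$, and the series converges
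uniformly. This gives the continuity in $\mu$.

\textbf{C.} The quantile function of $\nu$ is continuous and maps $[0,1]$ onto
$[a,b]$. So if laws on $[a,b]$ converge weakly to $\nu$, their quantile
functions converge uniformly. Hence the laws which are $h$-close to $\nu$ form a
weak neighbourhood of $\nu$. The laws satisfying (H) are weakly dense. For the
last assertion, take $\nu$ uniform on $[a,b]$. $\square$

\begin{remark}
Consider the Cayley graph of the lamplighter group $\Z_N\wr\Z^d$ whose
generators are the unit moves and the changes $\pm1$ of the current lamp. Its
spectral measure is $d\cN_\mu$, where $\mu$ is the law of $2\cos(2\pi j/N)$ with
$j$ uniform on $\Z_N$ (see \cite{Ar}). These laws converge to the arcsine law,
which satisfies (H) with $\alpha=1/2$. So for $d\geq3$ and large $N$ this
spectral measure has a $C^\infty$ density.
\end{remark}

\begin{remark}
In dimension two, a droplet with a contour of $n$ cubes may have an area of
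order $n^2$. The strip of analyticity is then only exponentially thin, and
\eqref{deriv} need not be summable. For two-valued potentials it is Proposition
\ref{disc} which is missing, because $h$ has to be small compared with
constants that depend on $\nu$.
\end{remark}

\end{document}
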